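\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IM}{\mathbb{M}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lspan}{span}
\newcommand{\ip}[1]{\mathopen{\langle}#1\mathclose{\rangle}}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
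\newtheorem{rem}[subsection]{Remark}
\title[Amenable and non-amenable unitary groups]{Amenable and non-amenable
unitary groups of tracial $\mathrm{C}^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove four results about a unital $\Cs$-algebra $A$ and its unitary group $\cU(A)$.
First, $\cU(A)$ is skew-amenable in the weak topology if and only if
$A$ has the QTS property and all its tracial GNS representations are hyperfinite.
Second, $A$ is strongly amenable if and only if it is nuclear and has the QTS property.
Third, there is a separable simple nuclear monotracial $A$ for which
$\cU(A)/\cU_0(A)$ contains a non-abelian free group, so that $\cU(A)$ is not amenable in norm.
Fourth, $\cU(A)$ is amenable in norm whenever $A$ is locally of type I.
This decides all the remaining implications in a conjecture of Alekseev, Schmidt, and Thom.
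\end{abstract}
\maketitle

\section{Introduction}
A unital $\Cs$-algebra $A$ is nuclear exactly when its unitary group $\cU(A)$
is amenable in the weak topology (\cite{paterson}).
This note concerns the variants of that theorem which involve traces.
A function $f$ on a topological group $G$ is right uniformly continuous if
$\sup_y|f(xy)-f(y)|\to0$ as $x\to1$.
One calls $G$ \emph{amenable} if the bounded functions of this kind carry a mean
invariant under left translations, and \emph{skew-amenable} if they carry one
invariant under right translations.
We write $T(A)$ for the set of tracial states, $\pi_\vp$ for the GNS representation
of a positive functional $\vp$, and $\cU_0(A)$ for the identity component of
$\cU(A)$ in the norm topology.
The algebra $A$ has the \emph{QTS property} if each of its nonzero quotients has a tracial state.

Alekseev, Schmidt, and Thom (\cite{ast}) conjectured that the following conditions
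on a unital separable $\Cs$-algebra $A$ are equivalent.
\begin{enumerate}[{\rm(a)}]
\item $A$ is nuclear and has the QTS property.
\item $A$ is symmetrically amenable.
\item $A$ is strongly amenable.
\item $\cU(A)$ is amenable in the norm topology.
\item $\cU(A)$ is skew-amenable in the weak topology.
\end{enumerate}
Here (b) asks for a flip-invariant bounded approximate diagonal, and (c) asks for an
approximate diagonal in the convex hull of $\{v^*\otimes v : v\in\cU(A)\}$.
It is known that (d) $\Rightarrow$ (c) $\Rightarrow$ (b) $\Leftrightarrow$ (a)
and (d) $\Rightarrow$ (e) (\cite{dix,ast}).
Ozawa (\cite{ozawa}) showed that (e) does not imply (a), by proving the following
theorem for algebras with finitely many extremal tracial states.
He also obtained (e) for simple finite nuclear $\cZ$-stable algebras.
We remove all such restrictions.

\begin{thm}\label{thm:1}
For a unital $\Cs$-algebra $A$, the following are equivalent.
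\begin{enumerate}[{\rm(i)}]
\item $\cU(A)$ is skew-amenable in the weak topology.
\item $A$ has the QTS property and $\pi_\tau(A)''$ is hyperfinite for every $\tau\in T(A)$.
\end{enumerate}
\end{thm}

The implication (i) $\Rightarrow$ (ii) is due to \cite{ps,ast}.
Our proof of the converse also shows that Johnson's strong amenability (\cite{johnson})
coincides with symmetric amenability, a question left open in \cite{dix,ast}.

\begin{thm}\label{thm:2}
A unital $\Cs$-algebra is strongly amenable if and only if it is nuclear and has
the QTS property. In that case it has a flip-invariant approximate diagonal in the
convex hull of $\{v^*\otimes v\}$.
\end{thm}

What remains of the conjecture is (a) $\Rightarrow$ (d).
This turns out to be false, even for simple algebras with a unique tracial state.

\begin{thm}\label{thm:3}
There is a unital separable simple nuclear monotracial $\Cs$-algebra $A$ such that
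$\cU(A)/\cU_0(A)$ contains the free group $\IF_2$.
In particular, $\cU(A)$ is not amenable in the norm topology.
\end{thm}

Thus (d) $\Rightarrow$ (c) $\Leftrightarrow$ (b) $\Leftrightarrow$ (a) $\Rightarrow$ (e),
and neither of the two outer implications can be reversed.
Theorem~\ref{thm:3} also refutes the second conjecture of \cite{ast}, that
$\cU(A)/\cU_0(A)$ is amenable for every nuclear $A$.
The closest earlier example that we know is the simple AH algebra of Toms (\cite{toms}),
for which $\cU(A)/\cU_0(A)\to K_1(A)$ is not injective.
By the next theorem, no AH algebra can serve for Theorem~\ref{thm:3}.
We say that $A$ is \emph{locally of type I} if every finite subset of $A$ can be
approximated in norm, arbitrarily well, by elements of a type I $\Cs$-subalgebra.

\begin{thm}\label{thm:4}
If a unital $\Cs$-algebra $A$ is locally of type I, then $\cU(A)$ is amenable in the norm topology.
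\end{thm}

This was proved in \cite{ast} for inductive limits of one-dimensional noncommutative
CW complexes, and was left open there for $C([0,1]^2,\IM_n)$.
The main step is that $C(X,K)$ is amenable in the uniform topology for every compact
space $X$ and compact connected Lie group $K$.
This answers the $C^0$ case of a question of Carey and Grundling (\cite{cg}),
previously known for paths and loops (\cite{mm,pestov}; see also \cite{pestov2}).

\begin{cor}
The algebra in Theorem~\ref{thm:3} is not locally of type I, and so it is not
approximately subhomogeneous (ASH).
On the other hand, every unital separable simple finite nuclear $\cZ$-stable
$\Cs$-algebra satisfying the UCT has a norm amenable unitary group.
\end{cor}

The first assertion is immediate. According to \cite{kt}, no unital separable simple
nuclear $\Cs$-algebra with a tracial state was known not to be ASH.
The second holds because the algebras in question are ASH by the classification theorem
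(\cite{elliott:range} and Corollary~D in \cite{cetww}).
It was obtained in \cite{ast} when $K_0$ is torsion-free.
Two questions that we do not settle are recorded in Remark~\ref{rem:open}.

\section{Proof of Theorems~\ref{thm:1} and \ref{thm:2}}
As in \cite{ozawa}, we translate a F{\o}lner set by a unitary element that comes from
Dixmier averaging. The new point is that a single tracial state, chosen before
the F{\o}lner set, suffices.
We use Theorem~1 in \cite{dix}: if $A$ is unital with the QTS property and
$\sup_{\tau\in T(A)}|\tau(a)|<\beta$, then some average of unitary conjugates of $a$
has norm less than $\beta$.

\begin{lem}\label{lem:trace}
Let $A$ be a unital $\Cs$-algebra with the QTS property. For every state $\vp$ on $A$,
there is $\tau\in T(A)$ such that
\[
\inf_{w\in\cU(A)}\vp(waw^*)\le\tau(a)\quad\mbox{for all }a\in A_+.
\]
\end{lem}
\begin{proof}
It suffices to show that $T(A)$ meets the weak$^*$-closed convex hull of the states
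$\vp(w\,\cdot\,w^*)$. If it does not, the Hahn--Banach theorem gives a self-adjoint $a$ with
\[
\sup_{\tau\in T(A)}\tau(a)<\beta:=\inf_{w}\vp(waw^*).
\]
After adding a scalar, $a$ is positive. Then some average of unitary conjugates of $a$
has norm less than $\beta$, although $\vp$ takes a value at least $\beta$ on it.
This is a contradiction.
\end{proof}

\begin{defn}
Let $E\subset\cU(A)$ be finite. An \emph{$E$-system} consists of a probability space $\Omega$,
measure-preserving maps $\theta_u\colon\Omega\to\Omega$ for $u\in E$, and a measurable map
$v\colon\Omega\to\cU(A)$ with finite range. Its \emph{defects} are the functions
\[
d_u(\omega):=v(\omega)u-v(\theta_u(\omega)).
\]
\end{defn}

\begin{prop}\label{prop:folner}
Let $A$ satisfy condition {\rm(ii)} of Theorem~\ref{thm:1}.
Let $\vp$ be a state on $A$, and let $\psi$ be either zero or a state with
$\pi_\psi(A)''$ hyperfinite.
Then for every finite $E\subset\cU(A)$ and $\ve>0$, there is an $E$-system with
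\[
\sum_{u\in E}\int_\Omega \bigl(\vp(d_ud_u^*)+\psi(d_u^*d_u)\bigr)<\ve.
\]
\end{prop}
\begin{proof}
Take $\tau$ for $\vp$ as in Lemma~\ref{lem:trace}, and let $(\pi,\xi)$ be the GNS
representation and cyclic vector of $\psi+\tau$.
The von Neumann algebra $M:=\pi(A)''$ is hyperfinite, being the direct sum of
$\pi_\psi(A)''$ and a direct summand of $\pi_\tau(A)''$.
Thus, given $\delta>0$, there are a finite-dimensional unital $*$-subalgebra $B\subset M$
and $\tilde u\in\cU(B)$ with $\|(\pi(u)-\tilde u)\xi\|<\delta$ for $u\in E$.
Let $\Omega:=\cU(B)$ with the Haar measure, and put $\theta_u(\omega):=\omega\tilde u$.
By Kaplansky's density theorem and compactness of $\Omega$, there is a Borel map
$v\colon\Omega\to\cU(A)$ with finite range such that
\[
\|(\pi(v(\omega))-\omega)\eta\|<\delta
\quad\mbox{for }\omega\in\Omega\mbox{ and }\eta\in\{\xi\}\cup\pi(E)\xi.
\]
From the identity
\[
\pi(d_u(\omega))=(\pi(v(\omega))-\omega)\pi(u)+\omega(\pi(u)-\tilde u)
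+(\omega\tilde u-\pi(v(\omega\tilde u)))
\]
we get $(\psi+\tau)(d_u^*d_u)<9\delta^2$.
Put $a:=\sum_u\int d_ud_u^*\in A_+$. Since $\tau$ is tracial, for small $\delta$ we have
\[
\tau(a)+\sum_u\int\psi(d_u^*d_u)<\ve.
\]
By the choice of $\tau$, this inequality persists when $\tau(a)$ is replaced with
$\vp(waw^*)$ for a suitable $w\in\cU(A)$.
Now replace $v$ with $wv$. This changes $a$ to $waw^*$ and leaves $d_u^*d_u$ unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Condition (i) implies the QTS property by \cite{ps} (see Section~4.3 in \cite{ast}),
and hyperfiniteness by Proposition~4.4 in \cite{ast}.

Assume (ii). Fix a finite set $E\subset\cU(A)$, a number $\ve>0$, and right uniformly
continuous functions $f_1,\ldots,f_n$ bounded by $1$.
There is a weak neighborhood $W$ of $1$ such that $|f_i(x)-f_i(y)|<\ve$ whenever $xy^*\in W$.
Since $A^*$ is spanned by states, the Cauchy--Schwarz inequality gives a state $\vp$
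and $\delta>0$ such that $W$ contains every unitary $z$ with $\vp((z-1)(z-1)^*)<\delta$.
For $z=xy^*$ one has $(z-1)(z-1)^*=(x-y)(x-y)^*$. Hence
\[
|f_i(x)-f_i(y)|\le\ve+2\delta^{-1}\vp((x-y)(x-y)^*)\quad\mbox{for all }x,y\in\cU(A).
\]
Apply Proposition~\ref{prop:folner} with $\psi=0$ and with $\ve\delta$ in place of $\ve$.
As $\theta_u$ preserves the measure,
\[
\Bigl|\int f_i(vu)-\int f_i(v)\Bigr|\le\int|f_i(vu)-f_i(v\circ\theta_u)|\le3\ve
\]
for all $i$ and $u\in E$.
A weak$^*$-limit point of the means $f\mapsto\int f(v)$ is therefore right invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The `only if' part is known (\cite{dix}).
Let $A$ be nuclear with the QTS property. Then $\pi_\vp(A)''$ is hyperfinite for every
state $\vp$ (\cite{connes,ce,elliott}).
We work in the projective tensor product $A\hat\otimes A$, with the bimodule structure
$a\cdot(x\otimes y)\cdot b=ax\otimes yb$.
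Let $\cD$ be the convex hull of $\{v^*\otimes v:v\in\cU(A)\}$.
Since the unitary elements span $A$, it suffices to show, for each finite
$E\subset\cU(A)$, that zero is in the norm closure of the convex set
\[
\{(u^*\cdot\Delta\cdot u-\Delta)_{u\in E}:\Delta\in\cD\}\subset(A\hat\otimes A)^E.
\]
If it is not, there are bounded bilinear forms $V_u$ on $A\times A$ such that
\begin{equation}\label{eq:sep}
\Re\sum_{u\in E}V_u(u^*\cdot\Delta\cdot u-\Delta)\geq1\quad\mbox{for all }\Delta\in\cD.
\end{equation}
By the noncommutative Grothendieck inequality (\cite{haagerup}), each bounded bilinear form
$V$ admits states $\vp_1,\ldots,\vp_4$ with
\[
|V(x,y)|\le\|V\|\,(\vp_1(x^*x)+\vp_2(xx^*))^{1/2}(\vp_3(y^*y)+\vp_4(yy^*))^{1/2}.
\]
Averaging the states involved, we find a state $\vp$ and $C>0$ such that
$|V_u(x,y)|\le C\|x\|_\sharp\|y\|_\sharp$ for all $u\in E$, where
$\|x\|_\sharp:=\vp(x^*x+xx^*)^{1/2}$. Thus
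\[
|V_u(x^*,x)-V_u(y^*,y)|\le2\sqrt2\,C\|x-y\|_\sharp\quad\mbox{for }x,y\in\cU(A).
\]
Take an $E$-system as in Proposition~\ref{prop:folner} with $\psi=\vp$, and put
$\Delta:=\int v^*\otimes v\in\cD$. Then
\[
u^*\cdot\Delta\cdot u-\Delta
=\int\bigl((vu)^*\otimes vu-(v\circ\theta_u)^*\otimes(v\circ\theta_u)\bigr).
\]
So the left hand side of \eqref{eq:sep} is at most
$2\sqrt2\,C\sum_u\int\|d_u\|_\sharp\le2\sqrt2\,C(|E|\ve)^{1/2}$.
For small $\ve$ this is a contradiction.

Finally we symmetrize as in \cite{dix}. For $\Delta=\sum_it_iv_i^*\otimes v_i\in\cD$,
the element $\Delta':=\sum_{i,j}t_it_jv_i^*v_j\otimes v_j^*v_i\in\cD$ is flip-invariant.
It is a convex combination of the images of $\Delta$ under the isometric bimodule maps
$x\otimes y\mapsto xv_j\otimes v_j^*y$.
Hence $\|a\cdot\Delta'-\Delta'\cdot a\|\le\|a\cdot\Delta-\Delta\cdot a\|$ for all $a\in A$.
\end{proof}

\section{Proof of Theorem~\ref{thm:3}}
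We first find a free group in $\cU(B)/\cU_0(B)$ for a non-simple algebra $B$, which is an
orbit-breaking subalgebra in the sense of Putnam (\cite{putnam}).
The two generators are modeled on the block diagonal factors of a CMV matrix (\cite{cmv}).
We then make the algebra simple by Villadsen's method of point evaluations twisted by
line bundles (\cite{villadsen}).
As in the work of Giol and Kerr (\cite{gk}), each coordinate of a shift space carries
its own copy of the bundle. This is what allows us to treat words of all lengths at once.

Let $\ID\subset\IC$ be the closed unit disc and $Y$ a compact metrizable space. Put
\[
X:=\IZ/2\times(\ID\times Y)^{\IZ}.
\]
We write $x=(\iota,(\alpha_n,y_n)_n)\in X$ and define the homeomorphism
\[
\sigma(x):=(\iota+1,(\alpha_{n+1},y_{n+1})_n).
\]
Let $S\in C(X)\rtimes\IZ$ be the canonical unitary element, with $S^*fS=f\circ\sigma$.
The crossed product has a faithful family of representations $(\pi_x)_{x\in X}$
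on $\ell_2\IZ$, given by
\[
\pi_x(f)\delta_n=f(\sigma^nx)\delta_n\quad\mbox{and}\quad\pi_x(S)\delta_n=\delta_{n+1}.
\]
For each fixed $b$, the map $x\mapsto\pi_x(b)$ is strongly continuous.

\begin{defn}
Let $B(Y)\subset C(X)\rtimes\IZ$ be the $\Cs$-subalgebra generated by $C(X)$ and the
elements $fS$, where $f\in C(X)$ vanishes on $\{x:|\alpha_0|=1\}$.
We view $C(Y)\subset B(Y)$ via the coordinate $y_0$.
\end{defn}

Since $\pi_x(fS)\delta_{n-1}=f(\sigma^nx)\delta_n$, we have the following key property:
\begin{equation}\label{eq:cut}
\mbox{if $|\alpha_n|=1$, then $\ell_2\{m\in\IZ:m<n\}$ reduces $\pi_x(B(Y))$.}
\end{equation}
The points $x$ with $|\alpha_n|=1$ for all large $|n|$ are dense in $X$, and for them
$\pi_x|_{B(Y)}$ is a direct sum of finite-dimensional representations.
So $B(Y)$ is residually finite-dimensional.
It is invariant under the dual circle action, with fixed point algebra $C(X)$.
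Hence it is nuclear, because a $\Cs$-algebra with an action of a compact group is nuclear
if the fixed point algebra is (Theorem~4.5.2 in \cite{bo}).
A continuous surjection $Y'\to Y$ induces a unital inclusion $B(Y)\subset B(Y')$.

Let $\cG$ be the group of continuous maps $g=[g_{ab}]\colon\ID\to\mathrm{U}(2)$ whose
values on $\partial\ID$ are diagonal.
We regard $g_{ab}$ as a function on $X$ via $\alpha_0$.
For $i\in\IZ/2$, let $\chi_i$ be the characteristic function of $\{x:\iota=i\}$, and put
\[
U_i(g):=S^*\chi_ig_{11}S+S^*\chi_ig_{12}+\chi_ig_{21}S+\chi_ig_{22}\in B(Y).
\]
The operator $\pi_x(U_i(g))$ acts as the matrix $g(\alpha_n)$ on
$\lspan\{\delta_{n-1},\delta_n\}$, for every $n$ with $\iota+n=i$ in $\IZ/2$.
Thus $U_i\colon\cG\to\cU(B(Y))$ is a continuous homomorphism.
For a nonzero integer $m$, put $\beta_m(\alpha):=\alpha^m$ if $m>0$ and
$\beta_m(\alpha):=\bar\alpha^{-m}$ if $m<0$. Define
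\[
g_m:=\begin{bmatrix}\beta_m&-(1-|\beta_m|^2)^{1/2}\\
(1-|\beta_m|^2)^{1/2}&\bar\beta_m\end{bmatrix}\in\cG
\quad\mbox{and}\quad u_i:=U_i(g_1).
\]
The maps $g_1^m$ and $g_m$ take values in $\mathrm{SU}(2)$ and agree on $\partial\ID$.
As $\pi_2(\mathrm{SU}(2))=0$, they are joined by a path in $\cG$.
So $u_i^m$ is homotopic to $U_i(g_m)$ in $\cU(B(Y))$.

\begin{prop}\label{prop:free}
Let $Y$ be a closed connected oriented manifold of dimension $2r>0$.
Let $q\in\IM_N(C(Y))$ be a projection of rank $r$ whose vector bundle $Q$ has nonzero
Euler number $e(Q)$, and put $p:=1\oplus q$.
Then for every nontrivial word $w\in\IF_2$, the unitary element $w(u_0,u_1)\oplus q$
of $p\IM_{N+1}(B(Y))p$ is not homotopic to the unit $p$.
\end{prop}
\begin{proof}
Write $w(u_0,u_1)=u_{i_k}^{m_k}\cdots u_{i_1}^{m_1}$, where $k\geq1$, $m_l\neq0$,
and $i_{l+1}=i_l+1$ in $\IZ/2$. This element is homotopic to
\[
W:=U_{i_k}(g_{m_k})\cdots U_{i_1}(g_{m_1}).
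\]
We embed $M:=\ID^k\times Y^{k+1}$ into $X$ as follows.
The free coordinates are $\alpha_1,\ldots,\alpha_k$ and $y_0,\ldots,y_k$.
All the other $\alpha_n$ equal $1$, all the other $y_n$ equal a base point, and $\iota:=i_1-1$.
Thus $\iota+l=i_l$ for every $l$.
Put $H_n:=\lspan\{\delta_0,\ldots,\delta_n\}$.
By \eqref{eq:cut}, $H_k$ reduces $\pi_x(B(Y))$ for $x\in M$.
Hence $\pi_x$ induces a unital representation $\Pi_x$ of $p\IM_{N+1}(B(Y))p$ on
\[
H_k\oplus Q_{y_0}\oplus\cdots\oplus Q_{y_k}\subset H_k\otimes\IC^{N+1},
\]
which depends continuously on $x\in M$.

For a unitary element $z\in p\IM_{N+1}(B(Y))p$, let $s_z(x)$ be the vector obtained from
$\Pi_x(z)\delta_0$ by deleting its component along $\delta_k\in H_k$.
Then $s_z$ is a continuous section of the complex vector bundle
\[
V:=H_{k-1}\oplus Q_{y_0}\oplus\cdots\oplus Q_{y_k}
\]
over $M$, whose real rank is $2k+2r(k+1)=\dim M$.
If $x\in\partial M$, then $|\alpha_n|=1$ for some $1\le n\le k$.
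In this case the deleted component is zero by \eqref{eq:cut}, and so $\|s_z(x)\|=1$.
Therefore the Euler number $\nu(z)\in\IZ$ of $V$ relative to $s_z|_{\partial M}$ is defined,
and it depends only on the homotopy class of $z$.
(It is the signed number of zeros of a generic perturbation of $s_z$.)
Since $s_p=\delta_0$ vanishes nowhere, $\nu(p)=0$.

We show that $\nu(W\oplus q)\neq0$. The section $s_{W\oplus q}$ has the form $(t,0,\ldots,0)$,
where $t\colon\ID^k\to H_{k-1}\cong\IC^k$ depends only on $\alpha=(\alpha_1,\ldots,\alpha_k)$.
By multiplicativity of the Euler class,
\[
\nu(W\oplus q)=\deg(t)\,e(Q)^{k+1},
\]
where $\deg(t)$ is the Brouwer degree of $t$ at $0$.
To compute it, let $W_l$ be the restriction of $\pi_x(U_{i_l}(g_{m_l}))$ to $H_k$, and put
$b_l:=\beta_{m_l}(\alpha_l)$ and $c_l:=(1-|b_l|^2)^{1/2}$.
Since $W_l\delta_{l-1}=b_l\delta_{l-1}+c_l\delta_l$, we have
\[
W_k\cdots W_1\delta_0=c_1\cdots c_k\,\delta_k+\sum_{l=1}^kc_1\cdots c_{l-1}b_l\,\eta_l,
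\quad\mbox{where }\eta_l:=W_k\cdots W_{l+1}\delta_{l-1}.
\]
For $j\geq2$, the operator $W_j$ does not couple $\delta_{j-2}$ with $\delta_{j-1}$,
and so it preserves $H_{j-2}$.
By induction, $W_j\cdots W_{l+1}\delta_{l-1}\in H_{j-2}$ for $l<j\le k$.
It follows that every $\eta_l$ lies in $H_{k-1}$, and that
\[
\ip{\eta_l,\eta_j}=\ip{W_j\cdots W_{l+1}\delta_{l-1},\delta_{j-1}}=0\quad\mbox{for }l<j.
\]
Thus $(\eta_1,\ldots,\eta_k)$ is an orthonormal basis of $H_{k-1}$ that depends continuously
on $\alpha$. As $\ID^k$ is contractible, $\deg(t)$ equals the degree of
$\alpha\mapsto(c_1\cdots c_{l-1}b_l)_{l=1}^k$.
The straight line homotopy from this map to $\alpha\mapsto(b_l)_{l=1}^k$ has no zeros on
$\partial(\ID^k)$. Indeed, at time $0$ its values there are unit vectors, and at positive
times its $l$-th coordinate is a positive multiple of $b_l$.
Since $\beta_m$ has degree $m$, we conclude that $\deg(t)=m_1\cdots m_k\neq0$.
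\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
We construct spaces $Y_j$, matrix projections $q_j$ over $C(Y_j)$, and algebras
\[
A_j:=p_j\IM_{N_j}(B(Y_j))p_j,\quad\mbox{where }p_j:=1\oplus q_j.
\]
Each $A_j$ is unital, separable, nuclear, and residually finite-dimensional.
We start with a one-point space $Y_0$ and $A_0:=B(Y_0)$.
Suppose that $A_0\subset\cdots\subset A_j$ have been constructed.
Fix a dense sequence in $A_j$, and let $F_j\subset A_j$ consist of the first $j$ terms of
each of the sequences fixed so far.
Choose a unital $*$-homomorphism $\kappa_j\colon A_j\to\IM_{n_j}$ such that
\[
n_j\geq2^j\rank p_j\quad\mbox{and}\quad\|\kappa_j(b)\|\geq\|b\|/2\ \mbox{ for }b\in F_j.
\]
Let $e_j$ be the rank one projection of the tautological line bundle over $\IC\IP^{n_j}$, and put
\[
Y_{j+1}:=Y_j\times\IC\IP^{n_j}\quad\mbox{and}\quad q_{j+1}:=q_j\oplus(1_{n_j}\otimes e_j).
\]
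Using $B(Y_j)\subset B(Y_{j+1})$, we embed $A_j$ unitally into $A_{j+1}$ by
\[
a\mapsto a\oplus(\kappa_j(a)\otimes e_j).
\]
The inductive limit $A$ is unital, separable, and nuclear.
We write $C_j$ for the unital homogeneous subalgebra $p_j\IM_{N_j}(C(Y_j))p_j$ of $A_j$.

We check that $A$ is simple. A nonzero closed ideal $I$ contains an element $a$ of norm one
from some $A_i$. There are $j\geq i$ and $b\in F_j$ with $\|a-b\|<1/4$.
Then $\|\kappa_j(a)\|>3/8-1/4>0$.
So $I$ contains $0\oplus(\kappa_j(a)\otimes e_j)$, which is a nowhere vanishing, hence full,
element of $C_{j+1}$. Thus $I=A$.

We check that $A$ is monotracial. Let $\tr$ denote the normalized matrix trace.
The traces $\tr\circ\kappa_j$ on $A_j$ have a limit point in $T(A)$.
Any $\tau\in T(A)$ is given on $C_{j+1}$ by integrating the normalized fiberwise trace.
So, with $\lambda_j:=\rank p_j/\rank p_{j+1}\le2^{-j}$, one has $\tau(p_j\oplus0)=\lambda_j$
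and $\tau(0\oplus(b\otimes e_j))=(1-\lambda_j)\tr(b)$ for $b\in\IM_{n_j}$.
Hence $|\tau(a)-\tr(\kappa_j(a))|\le2\lambda_j\|a\|$ for all $j$ and $a\in A_j$,
which determines $\tau$.

Finally, suppose that $w(u_0,u_1)\in\cU(A_0)$ belongs to $\cU_0(A)$ for a nontrivial word $w$.
Then it belongs to $\cU_0(A_j)$ for some $j\geq1$.
Its image in $A_j$ is $w(u_0,u_1)\oplus z$, where $z$ is a unitary element of the
finite-dimensional algebra $\bigoplus_{l<j}\IM_{n_l}\otimes e_l$ with unit $q_j$.
Hence $w(u_0,u_1)\oplus q_j\in\cU_0(A_j)$.
But $\dim Y_j=2\rank q_j$, and the bundle of $q_j$ has Euler number $\pm1$, because the
$n$-th power of the first Chern class of the tautological bundle generates $H^{2n}(\IC\IP^n)$.
This contradicts Proposition~\ref{prop:free}.
So $u_0$ and $u_1$ generate a copy of $\IF_2$ in $\cU(A)/\cU_0(A)$.
This discrete quotient of $\cU(A)$ is not amenable, and therefore neither is $\cU(A)$.
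\end{proof}

\section{Proof of Theorem~\ref{thm:4}}
Amenability of topological groups passes to open subgroups and to extensions
(Proposition~4.1 in \cite{gh}).
The groups in this section carry bi-invariant metrics, and groups of maps carry the
supremum metric.

\begin{lem}\label{lem:push}
A group $G$ with a bi-invariant metric is amenable if the following holds.
For every finite $E\subset G$ and $\ve>0$, there are an amenable group $H$ with a
bi-invariant metric, a uniformly continuous map $\Phi\colon H\to G$, and elements
$\gamma_u\in H$ such that $\dist(\Phi(\gamma_uh),u\Phi(h))\le\ve$ for all $u\in E$ and $h\in H$.
\end{lem}
\begin{proof}
Let $m$ be an invariant mean on $H$. The values of the mean $f\mapsto m(f\circ\Phi)$ at $f$
and at $f(u\,\cdot\,)$ differ by at most the modulus of continuity of $f$ at $\ve$.
So any weak$^*$-limit point of these means is left invariant.
\end{proof}

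For example, if $C(X,K)$ is amenable and $x_0\in X$, then so is the subgroup
$\{g:g(x_0)=1\}$. To see this, take $\Phi(g):=g\,g(x_0)^{-1}$ and $\gamma_u:=u$.
We rely on the theorem that $C([0,1],K)$ is amenable for every compact connected Lie group $K$,
which Pestov (\cite{pestov}) derived from \cite{mm}. It follows that
\[
P:=\{g\in C([0,1],K):g(0)=1\}
\]
is amenable.

\begin{prop}\label{prop:gauge}
For every compact Hausdorff space $X$ and every compact connected Lie group $K$,
the group $G:=C(X,K)$ is amenable.
\end{prop}
\begin{proof}
A finite set $E\subset G$ defines a map $X\to K^E$, and the range of the induced homomorphism
$C(K^E,K)\to G$ contains $E$.
By Lemma~\ref{lem:push}, we may thus assume that $X$ is a connected compact smooth manifold,
say of dimension $d$.
The identity component $G_0$ is open, and $G/G_0=[X,K]$ is nilpotent by a theorem of
G.~W.~Whitehead (\cite{whitehead}). So it suffices to treat $G_0$.

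Let a finite set $E\subset G_0$ and $\ve>0$ be given.
Each $u\in E$ lifts to a continuous map $\tilde u\colon X\to P$ with $\tilde u(x)(1)=u(x)$.
Triangulate $X$ so finely that every $\tilde u$ varies by less than $\ve$ on each simplex.
Let $x_0,\ldots,x_n$ be the vertices and $\lambda_0,\ldots,\lambda_n\in C(X)$ the barycentric
coordinates. Put $t_j:=\sum_{l\geq j}\lambda_l$, so that $t_0=1$ and $t_{n+1}=0$.
Define $\Phi\colon P^{n+1}\to G$ by
\[
\Phi(g_0,\ldots,g_n)(x):=\prod_{j=0}^n g_j(t_j(x))\,g_j(t_{j+1}(x))^{-1},
\]
with the factors written from left to right in increasing order of $j$.
The map $\Phi$ is Lipschitz, and it takes values in $G_0$ since $P^{n+1}$ is connected.

Put $\gamma_u:=(\tilde u(x_j))_j\in P^{n+1}$, and fix $g=(g_j)_j$ and $x\in X$.
We compare $\Phi(\gamma_ug)(x)$ with $\Phi((\gamma g_j)_j)(x)$, where $\gamma:=\tilde u(x)$.
If $\lambda_j(x)=0$, the $j$-th factor is $1$ in both products.
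There are at most $d+1$ other indices, and for each of them the two factors are within $2\ve$.
On the other hand, in
\[
\Phi((\gamma g_j)_j)(x)
=\prod_{j=0}^n\gamma(t_j(x))\,g_j(t_j(x))\,g_j(t_{j+1}(x))^{-1}\,\gamma(t_{j+1}(x))^{-1}
\]
the adjacent values of $\gamma$ cancel, leaving
$\gamma(1)\Phi(g)(x)\gamma(0)^{-1}=u(x)\Phi(g)(x)$.
Hence $\dist(\Phi(\gamma_ug),u\Phi(g))\le2(d+1)\ve$.
As $P^{n+1}$ is amenable, Lemma~\ref{lem:push} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
For a possibly non-unital $\Cs$-algebra $A$, let $\cU(A)$ be the group of unitary elements of
the unitization that lie in $1+A$. Let $\cA$ be the class of $A$ for which $\cU(A)$ is
amenable in norm. It has the following properties.
\begin{enumerate}[{\rm(1)}]
\item It contains $C_0(\Omega,\IM_n)$ for every locally compact $\Omega$.
This is the based version of Proposition~\ref{prop:gauge} for the one-point compactification.
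\item It is closed under local approximation by subalgebras.
Indeed, if $u\in\cU(A)$ is close to $1+B$, then it is close to $\cU(B)$ by polar decomposition,
and Lemma~\ref{lem:push} applies to the inclusions $\cU(B)\subset\cU(A)$.
\item It is closed under extensions.
Indeed, the homomorphism $\cU(A)\to\cU(A/I)$ is open and has kernel $\cU(I)$.
\item If every nonzero quotient of $A$ has a nonzero ideal in $\cA$, then $A\in\cA$.
Indeed, by (2) and Zorn's lemma there is an ideal of $A$ that is maximal among those in $\cA$,
and by (3) it equals $A$.
\end{enumerate}

A nonzero subhomogeneous algebra has a nonzero homogeneous ideal.
The latter is the section algebra of a locally trivial matrix bundle (\cite{fell}),
and so it has a nonzero ideal of the form $C_0(\Omega,\IM_n)$.
By (1) and (4), all subhomogeneous algebras belong to $\cA$.

Next, a nonzero type I algebra $A$ has a nonzero commutative hereditary subalgebra $D$
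(Section~6.1 in \cite{pedersen}).
For $a_1,\ldots,a_k\in A$, the closed linear span of $\bigcup_{i,j}a_iDa_j^*$ is a
$\Cs$-subalgebra. In any irreducible representation of $A$, the algebra $D$ lives on a
subspace of dimension at most one, and hence this subalgebra lives on a subspace of
dimension at most $k$. So it is subhomogeneous.
These subalgebras form a directed family whose union is dense in the ideal generated by $D$.
By (2), this ideal belongs to $\cA$.
Since quotients of type I algebras are of type I, (4) shows that $\cA$ contains every
type I algebra. One more application of (2) completes the proof.
\end{proof}

\begin{rem}\label{rem:open}
Ozawa (\cite{ozawa}) also considers amenability of $\cU(A)$ in the uniform $2$-norm
$\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$.
Theorem~\ref{thm:4} gives this for every $A$ that is locally of type I, whatever $T(A)$ may be.
We have not been able to decide whether it follows from condition (ii) of Theorem~\ref{thm:1}
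in general. Nor do we know whether (a) implies (d) for all $\cZ$-stable algebras.
\end{rem}

\end{document}
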